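# The Coleman–Weinberg masses in lattice Higgs models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coleman and Weinberg predicted that gauge field fluctuations make both particles of massless scalar electrodynamics massive, with squared mass ratio $3g^2/8\pi^2$. We prove this for the Wilson action on the infinite lattice. For the $U(1)$ and $SU(2)$ Higgs models in three and four dimensions, with quartic coupling of order $g^4$, we establish a mass gap and find the exact asymptotics of the scalar and vector masses as $g\to0$. First, a Bałaban-type variational problem with a block-averaging constraint locates the vacuum. Then, exponential decay of lattice Green functions and a contraction argument show that the effective action of the Higgs modulus is convex. A finite-size criterion carries the two masses to infinite volume.

## 1 Introduction

In the usual Higgs mechanism the masses are read off from the second derivative of the classical action at its minimum. Coleman and Weinberg [CW73] proposed that they can instead be produced by quantum fluctuations. If the quartic coupling is of the order of the fourth power of the gauge coupling $g$, the one-loop contribution of the gauge field is as large as the classical potential. It creates a new vacuum even when the renormalized mass parameter vanishes. For scalar electrodynamics in four dimensions the resulting masses should satisfy

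$$\frac{m_S^2}{m_V^2}\simeq\frac{3g^2}{8\pi^2}.\tag{1.1}$$

This is the original example of dimensional transmutation. Its derivation is perturbative, and we ask whether it describes the spectrum of the lattice theory.

Rigorous results on massive Higgs phases concern other regimes. Convergent expansions give a gap at strong gauge coupling or at large Higgs length [OS78, Se82]. The closest result is that of Bałaban, Brydges, Imbrie and Jaffe [BBIJ84], who proved a gap in the weakly coupled non-compact abelian model with classical masses of order one. Gaussian scaling limits at fixed Higgs length were found in [Ch24, RYZ26], and a gap for a twisted compactification of pure gauge theory in [Mi26]. In these weak-coupling results the mass is already present in the quadratic part of the action. Dynamically generated masses are understood in several two-dimensional models, see e.g. [KMR95, Op26]. To our knowledge neither (1.1) nor the positivity of $m_S$ has been proved in the Coleman–Weinberg regime. The difficulty is that the vacuum is not close to a minimum of the action, and the action need not be convex there.

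The block constraint of Section 3 is modelled on the treatment of Bałaban's variational problem [Ba85] by Dybalski, Stottmeister and Tanimoto [DST24]. There, a constraint on block averages removes the flat directions of the action. Together with a small field condition it confines the field in the supremum norm. The constrained Hessian is strictly positive, so its inverse decays exponentially [BJ85], and a contraction argument works uniformly in the volume.

We use two constraints. The first fixes a covariant block average $\Psi$ of the Higgs field. The constrained minimum is non-degenerate for every $\Psi$, including $\Psi=0$, and steepest descent around it produces the Coleman–Weinberg potential $V$. Chessboard estimates, used as in the theory of order by disorder [BCK04], then confine the Higgs modulus near the minimum $\rho$ of $V$. The second constraint fixes this modulus at every site. The remaining Hessian is close to the Proca operator of mass $\rho$, and a contraction argument compares the conditional measure locally with the Proca field. This gives the second derivative of the effective action of the modulus:

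$$g^2S''\simeq-\Delta+g^2V''(\rho).\tag{1.2}$$

Large fields can be discarded only on tori whose size is a power of $1/g$. To pass to infinite volume we use the box-doubling criterion of [Op26, Section 2], extended to higher dimensions in [Gr26]. The vector mass is larger than the gap by a factor of order $1/g$, so it requires a version of this criterion for one symmetry sector.

Two questions remain for future work. Our estimates are not uniform in the ratio of the quartic coupling to $g^4$, so they do not reach the range where the running of the couplings matters. Also, we identify the bottom of the spectrum in two sectors, but we do not construct isolated one-particle shells.

The result is stated in Subsection 1.1, and Section 2 collects preliminaries. Section 3 treats the block problem and the large fields. In Section 4 we prove (1.2) and determine the masses. Appendix A contains the doubling criterion and Appendix B the contraction lemma.

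**Notation**

1. The dimension is $d\in\{3,4\}$. We denote by $\Omega$ a discrete torus whose sides $\mathbf n=(n_1,\dots,n_d)$ are powers of two, at least $4$. Doubling $n_i$ gives $2_i\mathbf n$.
2. The first coordinate is time, $\tau_t$ is the time translation, and $\Omega_\perp$ is a time slice.
3. Bonds $b=(b_-,b_+)$ are positively oriented. Their coordinates are those of their midpoints. We set $\partial f(b)=f(b_-)-f(b_+)$, and $\operatorname{curl}A(p)$ is the oriented sum of $A$ around the plaquette $p$.
4. $\|\cdot\|$ is the $\ell^2$-norm. We write $\omega(k)=\sum_i(2-2\cos k_i)$ and $\int_k=\int_{[-\pi,\pi]^d}d^dk/(2\pi)^d$.
5. We set $\ell=\log(1/g)$. The numbers $L\in[g^{-1/20},2g^{-1/20})$ and $n_0\in[\ell^2/g,2\ell^2/g)$ are powers of two, and $\eta=L^{-1/3}$.
6. Constants $c,C>0$ may change from line to line. They depend neither on $g$ nor on the volume. All statements are for $g$ sufficiently small, and $o(1)$ refers to $g\to0$.

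### 1.1 The setting and results

Let $E$ be $\mathbb C$ or the quaternions $\mathbb H$, and let $G$ be the unit sphere of $E$. Thus $G=U(1)$ or $SU(2)$, of dimension $q=1$ or $3$. A configuration consists of $U(b)\in G$ and $\Phi(x)\in E$. The action is

$$\mathcal A=g^{-2}\mathcal E+\sum_xv(|\Phi(x)|),\qquad v(r)=\frac\mu2r^2+\frac\kappa4r^4,$$

$$\mathcal E=\frac12\sum_p|U(\partial p)-1|^2+\frac12\sum_b|\Phi(b_-)-U(b)\Phi(b_+)|^2,$$

where $U(\partial p)$ is the holonomy around $p$, and $\mu\in\mathbb R$, $\kappa>0$ are fixed. The canonically normalized field $\Phi/g$ has bare squared mass $\mu g^2$ and quartic coupling $\kappa g^4$. We denote by $Z(\mathbf n)$ and $\langle\cdot\rangle_{\mathbf n}$ the partition function and expectation of $e^{-\mathcal A}dU\,d\Phi$.

An *observable* is a bounded, real, measurable, gauge-invariant function of finitely many variables. *Charge conjugation* $\mathsf C$ applies $z\mapsto jzj^{-1}$ to all $U(b)$ and $\Phi(x)$, where $j$ is the quaternion unit. On $\mathbb C\subset\mathbb H$ this is complex conjugation. An observable is *odd* if it changes sign under $\mathsf C$.

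Given an infinite-volume state, let $m_S$ be the supremum of all $m$ such that

$$\langle F\,\tau_tF'\rangle-\langle F\rangle\langle F'\rangle=O(e^{-mt}),\qquad t\to\infty,$$

for all observables $F,F'$. This is the mass gap. Let $m_V$ be defined in the same way with odd observables. The Coleman–Weinberg potential is

$$V(r)=v(r)+\frac{q(d-1)}2\int_k\log\Big(1+\frac{r^2}{\omega(k)}\Big),\qquad r\ge0.$$

**Theorem 1.** *Suppose that $\min V<0$. Then $V$ has a unique minimizer $\rho>0$, and $V''(\rho)>0$. For sufficiently small $g$, the expectations of all observables on cubic tori of side $2^k$ converge as $k\to\infty$. In the limit state,*

$$\lim_{g\to0}\frac{m_S}{g}=\sqrt{V''(\rho)},\qquad\lim_{g\to0}m_V=2\operatorname{arsinh}\frac\rho2.$$

The massless theory is defined by the renormalization condition $V''(0)=0$, that is, by $\mu=\mu_0:=-q(d-1)\int_k\omega^{-1}$.

**Theorem 2.** *For $\mu=\mu_0$ the hypothesis of Theorem 1 holds for every $\kappa>0$. If $d=4$, then*

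$$\lim_{\kappa\to\infty}\lim_{g\to0}\frac{m_S^2}{g^2m_V^2}=\frac{3q}{8\pi^2},\qquad\lim_{g\to0}\log m_V=-\frac{8\pi^2}{3q}\kappa+O(1)\quad(\kappa\to\infty).$$

Both theorems are proved in Subsection 4.6.

**Remark 1.1.**

1. The limit $\kappa\to\infty$ makes $m_V$ small compared with the cutoff. For $q=1$ we obtain (1.1).
2. The negative value $\mu_0$ only cancels the one-loop mass term. For $d=4$ and large $\kappa$ we have $v''(\rho)=\mu_0+3\kappa\rho^2<0$, so the classical potential is concave at the vacuum.
3. By continuity, Theorem 1 also applies to $\mu$ slightly above $\mu_0$, where $V''(0)>0$.

From now on we assume $\min V<0$, and we write $M_S=g\sqrt{V''(\rho)}$ and $M_V=2\operatorname{arsinh}(\rho/2)$.

## 2 Preparations

### 2.1 The effective potential

**Lemma 2.1.** *The minimizer $\rho$ of $V$ is unique and positive, $V''(\rho)>0$, and*

$$V(r)-V(\rho)\ge c\min\{1,(r-\rho)^2\}.\tag{2.1}$$

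**Proof.** Let $\tilde V(s)=V(\sqrt s)$. Its second derivative $\frac\kappa2-\frac{q(d-1)}2\int_k(\omega+s)^{-2}$ is strictly increasing. Any minimizer $s_0$ is positive, because $\tilde V(0)=0$. If $\tilde V''(s_0)\le0$, then $\tilde V'>0$ on $(0,s_0)$, which contradicts $\tilde V(s_0)<0$. So all minimizers lie on the half-line where $\tilde V''>0$, and there is only one. Since $V\to\infty$, (2.1) follows. $\square$

### 2.2 Reflection positivity

Let $\nu$ be the product probability measure proportional to $e^{-\sum_xv(|\Phi(x)|)}dU\,d\Phi$. Both $\nu$ and $\langle\cdot\rangle_{\mathbf n}$ are reflection positive in lattice hyperplanes. Indeed, given the variables in two opposite hyperplanes, the two halves of the torus are independent and have mirror-image laws.

We use the resulting chessboard estimate [FILS78] in the following form. Let $l$ be a power of two with $2l\le\min_in_i$, and tile $\Omega$ by translates of $\{0,\dots,l\}^d$ which share their faces. For each tile $y$, let $f_y\ge0$ be a function of the variables in one cube, invariant under the coordinate reflections of that cube. Write $f_y^{(z)}$ for its copy in the tile $z$. Then, for either measure,

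$$\Big\langle\prod_yf_y^{(y)}\Big\rangle\le\prod_y\Big\langle\prod_zf_y^{(z)}\Big\rangle^{l^d/|\Omega|}.\tag{2.2}$$

In each direction $i$ we have $Z(\mathbf n)=\operatorname{Tr}T^{n_i}$. The kernel of $T$ is the weight of two adjacent slices, with the terms inside the slices halved and the connecting bonds integrated out. It is symmetric, strictly positive, square integrable and gauge invariant in each argument. So $\hat T=T/\|T\|$ has eigenvalues $\theta_0=1$ and $|\theta_j|<1$ for $j\ge1$, with eigenfunctions $\psi_j$ and $\psi_0>0$. We choose each $\psi_j$ even or odd under $\mathsf C$. Set

$$X_i(\mathbf n)=\sum_{j\ge1}\theta_j^{n_i},\qquad D_i(\mathbf n)=2\log Z(\mathbf n)-\log Z(2_i\mathbf n),\qquad\delta_n=\max_i\max_{\mathbf n\in\{n,2n\}^d}D_i(\mathbf n).\tag{2.3}$$

### 2.3 Small field configurations

Write $\Phi=ru$ with $r=|\Phi|$ and $u\in G$. Put $W(b)=u(b_-)^{-1}U(b)u(b_+)$ and $a=g^{-1}\operatorname{Im}W\in\mathbb R^q$. Observables are functions of $(r,W)$, and

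$$|\Phi(b_-)-U(b)\Phi(b_+)|^2=|\partial r(b)|^2+r(b_-)r(b_+)|W(b)-1|^2.\tag{2.4}$$

The small field region $\mathrm{Conf}_\eta$ is defined by the following conditions for all $x$, $b$ and $\alpha=1,\dots,q$:

$$|r(x)-\rho|\le\eta,\qquad\operatorname{Re}W(b)>0,\qquad|a^\alpha(b)|\le\ell^3.\tag{2.5}$$

In the coordinates $(r,a)$ it is a product of intervals, invariant under $\mathsf C$.

On this region $W=\sqrt{1-g^2|a|^2}+ga$. The measure $d\Phi$ contributes $r^qdr$, and Haar measure is proportional to $(1-g^2|a|^2)^{-1/2}da$. Up to a constant factor per site, the weight is therefore $\exp(-\frac1{2g^2}\|\partial r\|^2-H(r,a))\,dr\,da$, where

$$H=\frac12\|\operatorname{curl}a\|^2+\frac12\sum_br(b_-)r(b_+)|a(b)|^2+\sum_x\tilde v(r(x))+H_1,\qquad\tilde v(r)=v(r)-q\log r.\tag{2.6}$$

The remainder $H_1$ has one term for each plaquette and bond. By Taylor's formula, each term and its first two derivatives are bounded by $g\ell^C$.

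## 3 Variational considerations

### 3.1 The constrained problem in a block

Let $B=\{0,\dots,L\}^d$, and let $\mathcal E_B$, $\mathcal A_B$ consist of the terms contained in $B$. Let $\gamma_x$ be the path from $0$ to $x$ which follows the first axis, then the second, and so on. These paths form a spanning tree. We define the covariant block average and the constrained integral

$$\mathcal C(U,\Phi)=\frac1{|B|}\sum_{x\in B}U(\gamma_x)\Phi(x),$$

$$z(\Psi)=\int dU\,d\Phi\ \mathbf 1(\mathcal E_B\le g^2L^{d+1})\,\delta(\mathcal C-\Psi)\,e^{-\mathcal A_B}.$$

The gauge transformation $x\mapsto U(\gamma_x)$ sets $U=1$ on the tree. It also linearizes the constraint, which becomes $Q\Phi=\Psi$ with $Q$ the arithmetic mean. In this gauge the constrained energy has the unique minimizer $U=1$, $\Phi=\Psi$.

We write $U=e^{gA}$ and $\Phi=\Psi+g\varphi$. The pair $(A,\varphi)$ belongs to the linear space $\mathcal X$ on which $A$ is $\operatorname{Im}E$-valued, $A=0$ on the tree, and $Q\varphi=0$. The quadratic part of $g^{-2}\mathcal E_B$ is

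$$K_\Psi(A,\varphi)=\tfrac12\|\operatorname{curl}A\|^2+\tfrac12\|\partial\varphi-A\Psi\|^2.$$

**Lemma 3.1.** *For every $\Psi$, we have $\|(A,\varphi)\|_\infty^2\le CL^2K_\Psi$ on $\mathcal X$. Moreover, every configuration in the tree gauge with $Q\Phi=\Psi$ and $\mathcal E_B\le g^2L^{d+1}$ has coordinates with $\|(A,\varphi)\|_\infty\le L^4$.*

**Proof.** Take a bond in direction $i$. Translate it by lowering its coordinates $x_d,x_{d-1},\dots,x_{i+1}$ to zero, in this order. It ends on the tree. On the way it sweeps at most $dL$ plaquettes whose other two bonds lie on the tree. Hence

$$|A(b)|\le dL\max_p|\operatorname{curl}A(p)|,\qquad|U(b)-1|\le dL\max_p|U(\partial p)-1|.$$

On tree bonds the covariant difference is the ordinary one. So the oscillation of $\varphi$ is at most $2dL\sqrt{2K_\Psi}$, and also at most $2dL\sqrt{2\mathcal E_B}/g$. Since $Q\varphi=0$, the oscillation bounds $\|\varphi\|_\infty$. Finally, $CL^{1+(d+1)/2}\le L^4$. $\square$

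### 3.2 Steepest descent

**Proposition 3.2.** *There is a number $f_0=f_0(g)$, with $|f_0|\le C\ell$, such that uniformly in $|\Psi|\le\ell$,*

$$|B|^{-1}\log z(\Psi)=f_0-V(|\Psi|)+O(\ell/L).$$

**Proof.** For $\|(A,\varphi)\|_\infty\le L^4$, Taylor's formula gives

$$|g^{-2}\mathcal E_B-K_\Psi|+\Big|\sum_{x\in B}v(|\Phi(x)|)-|B|v(|\Psi|)\Big|\le C|B|g\ell^3L^{12}\le gL^{17}=o(1).$$

The Haar density is constant on this set up to a factor $1+o(1)$. By Lemma 3.1, the integration domain lies in this set and contains $\{K_\Psi\le L^{d+1}/2\}$.

In the Gaussian measure proportional to $e^{-K_\Psi}$, the mean of $K_\Psi$ is $\frac12\dim\mathcal X\le CL^d$. By Markov's inequality the domain has Gaussian probability at least $1/2$. Thus

$$z(\Psi)=e^{O(1)}\,\mathcal J\,e^{-|B|v(|\Psi|)}\int_{\mathcal X}e^{-K_\Psi},$$

where the Jacobian $\mathcal J=g^{\dim\mathcal X}e^{O(|B|)}$ does not depend on $\Psi$. Put $f_0=|B|^{-1}\log(\mathcal J\int_{\mathcal X}e^{-K_0})$. By Lemma 3.1 the eigenvalues of $K_0$ lie in $[L^{-C},C]$, so $|f_0|\le C\ell$.

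Let $\Pi$ be the orthogonal projection onto $(\operatorname{Ran}\partial)^\perp$. Integrating over $\varphi$ gives a factor independent of $\Psi$ and leaves the form

$$\tfrac12\|\operatorname{curl}\Pi A\|^2+\tfrac12|\Psi|^2\|\Pi A\|^2.$$

The map $\Pi$ is a bijection from the fields vanishing on the tree onto $(\operatorname{Ran}\partial)^\perp$. Therefore

$$\frac{\int e^{-K_\Psi}}{\int e^{-K_0}}=\prod_\lambda\Big(1+\frac{|\Psi|^2}\lambda\Big)^{-q/2},\tag{3.1}$$

where $\lambda$ runs over the eigenvalues of $\operatorname{curl}^*\operatorname{curl}$ on real bond fields orthogonal to $\operatorname{Ran}\partial$.

The box is a product of paths. So $\partial\partial^*+\operatorname{curl}^*\operatorname{curl}$ has eigenvalues $\omega(k)$ with $k\in h\{0,\dots,L\}^d$ and $h=\pi/(L+1)$. Each occurs once for every non-zero component of $k$. For $k\ne0$, one copy belongs to $\operatorname{Ran}\partial$.

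The points $k$ with a vanishing component contribute $O(\ell L^{d-1})$ to the logarithm of (3.1). All other points occur $d-1$ times. The function $\log(1+|\Psi|^2/\omega(k))$ decreases in each $k_i\in[0,\pi]$, so its Riemann sum over these points lies between its integrals over $[h,\pi]^d$ and $[0,\pi]^d$. These integrals differ by at most

$$C\int_0^h\log(1+C\ell^2/s^2)\,ds\le C\ell/L.$$

This proves the claim. $\square$

### 3.3 Probability of large fields

A *layer* consists of the sites and bonds with $j\le x_1\le j+1$. We call it *good* if (2.5) holds in it with $3\eta/4$ in place of $\eta$, and *bad* otherwise.

**Proposition 3.3.** *Let all $n_i\ge L^2$. Any $k$ given distinct layers are all bad with probability at most $(|\Omega_\perp|e^{-c\ell^4})^k$.*

**Proof.** We first bound $Z$ from below. The energies of the tiles of side $L$ sum to at least $\mathcal E$. So (2.2) for $\nu$ gives

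$$\int e^{-\mathcal E/g^2}d\nu\ge\Big(\int e^{-\mathcal E_B/g^2}d\nu\Big)^{|\Omega|/L^d}.$$

On the right we restrict $\Psi$ to the ball of radius $g$ around $\rho$ and use Proposition 3.2. Since $|B|/L^d=1+O(1/L)$ and $|f_0|\le C\ell$, we obtain

$$|\Omega|^{-1}\log Z\ge f_0-V(\rho)-C\ell/L.\tag{3.2}$$

Call a unit cube *rough* if it contains a plaquette with $|U(\partial p)-1|>g\ell^2$, a bond with $|\Phi(b_-)-U(b)\Phi(b_+)|>g\ell^2$, or a site with $|\Phi|>\ell$. If all cubes are rough, then

$$g^{-2}\mathcal E+\frac\kappa8\sum_x|\Phi(x)|^4\ge c\ell^4|\Omega|.$$

By (3.2), this event has probability at most $e^{-c\ell^4|\Omega|}$.

Call a unit cube *displaced* if it is not rough and $|r-\rho|\ge\eta/2$ at all its sites. To estimate the event that all cubes are displaced, choose disjoint translates of $B$ which cover all but $C|\Omega|/L$ sites. Drop all terms of $\mathcal E$ not contained in one of them.

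In each translate, $\mathcal E_B\le g^2L^{d+1}$ and $|\Psi|\le\ell$. Lemma 3.1 gives $||\Psi|-\rho|\ge\eta/2-gL^4\ge\eta/3$. By Proposition 3.2 and (2.1), the unnormalized weight of the event is at most

$$\exp\big(|\Omega|(f_0-V(\rho)-c\eta^2+C\ell/L)\big).$$

As $\eta^2=L^{-2/3}\gg\ell/L$, its probability is at most $e^{-c\eta^2|\Omega|}$.

A bad layer contains a rough cube or a row of $L$ displaced cubes in direction $d$. Indeed, suppose that none of its cubes is rough. If $|r-\rho|\le3\eta/4$ throughout the layer, then (2.4) gives $|W-1|\le Cg\ell^2$, and the layer is good. Otherwise, take a row through a site with $|r-\rho|>3\eta/4$. Along it $r$ varies by at most $CLg\ell^2\le\eta/4$, so its cubes are displaced.

Distinct layers have no cube in common. We sum over the positions of the cubes and rows and apply (2.2) with $l=1$. This gives the bound $\big(|\Omega_\perp|(e^{-c\ell^4}+e^{-cL^{1/3}})\big)^k$. $\square$

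## 4 Analytic considerations

We now work in the small field region on a lattice $\Lambda$, which is either a torus or a slab $\{0,\dots,t\}\times\Omega_\perp$. On a slab, the variables in the two end slices are frozen at arbitrary values obeying (2.5). The other variables are called *free*. In Lemmas 4.2, 4.3 and Proposition 4.4 all sides of $\Lambda$ lie between $n_0$ and $4n_0$. Lemma 4.1 needs no such restriction.

For fixed $r$ define

$$e^{-\Gamma(r)}=\int e^{-H(r,a)}da,\qquad S(r)=\frac1{2g^2}\|\partial r\|^2+\Gamma(r),$$

where the free $a$ are integrated over the range (2.5). We write $\mathbb E_r$ and $\operatorname{Cov}_r$ for the expectation and covariance in this integral. The marginal density of $r$ is proportional to $e^{-S}$.

### 4.1 Strict positivity and exponential decay

Let $P=\operatorname{curl}^*\operatorname{curl}+\rho^2$ be the Proca operator.

**Lemma 4.1.** *There is $c_0>0$ such that $a\mapsto H(r,a)$ satisfies condition (B.1) of Appendix B, with $\gamma$ independent of $g,r,\Lambda$, for the following weights:*

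1. *$w(b)=e^{c_0\psi(b)}$, where $\psi$ has Lipschitz constant $1$;*
2. *$w(b)=e^{mb_1}$ on a slab, for any fixed $0<m<M_V$.*

*In particular, if the bonds on which $F$ and $F'$ depend are at distance $R$, then*

$$|\operatorname{Cov}_r(F,F')|\le C\sup\|\nabla_aF\|\,\sup\|\nabla_aF'\|\,e^{-c_0R}.\tag{4.1}$$

**Proof.** By (2.6), the Hessian differs from $P$ by a finite-range matrix with entries $O(\eta)$. So it suffices to consider $P\ge\rho^2$. In the first case, conjugation by $w$ changes $P$ by $O(c_0)$ in norm, and we take $c_0$ small.

In the second case, consider $\langle\operatorname{curl}(w\xi),\operatorname{curl}(w^{-1}\xi)\rangle$. Spatial plaquettes contribute squares. For a temporal plaquette, let $\xi_\pm$ be the values on its two spatial bonds, and let $\xi_0$ be the oriented sum over its temporal bonds. Its contribution is

$$\big|\cosh\tfrac m2\,(\xi_+-\xi_-)+\xi_0\big|^2-\sinh^2\tfrac m2\,|\xi_++\xi_-|^2.$$

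Hence $\langle w\xi,Pw^{-1}\xi\rangle\ge(\rho^2-4\sinh^2\frac m2)\|\xi\|^2$.

For (4.1), apply Lemma B.1(b) with $\psi$ the distance to the support of $F$. $\square$

On $\mathbb Z^d$, the same estimate gives $\|wP^{-1}w^{-1}\|\le C$ for weights of the first kind with bounded $\psi$. So the kernel of $P^{-1}$ decays exponentially, as in the Bałaban–Jaffe lemma [BJ85; DST24, Appendix A]. Let $\mathbb E_P$ be the centred Gaussian expectation on $\mathbb Z^d$ in which the $q$ components of $a$ are independent with covariance $P^{-1}$.

We call $x$ a *bulk site* if its distance from the ends is at least $4\ell^2$. On a torus all sites are bulk sites.

**Lemma 4.2.** *Let $x$ be a bulk site and $|x-y|\le\ell^2$. Let $F$ be a polynomial of degree at most four, with bounded coefficients, in the variables $a(b)$ within distance $2$ of $\{x,y\}$. Then $|\mathbb E_rF-\mathbb E_PF|\le\eta\ell^C$.*

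**Proof.** Let $\tilde H=\frac12\langle a,P_\Lambda a\rangle$, where $P_\Lambda$ is the restriction of $P$ to the free bonds. Each component of $\nabla_a(H-\tilde H)$ is bounded by $\eta\ell^C$, except next to the ends, where the bound is $\ell^C$. Apply Lemma B.1(a) with $\psi=-\operatorname{dist}(\cdot,\{x,y\})$. It couples the two measures so that the relevant variables differ by at most $\eta\ell^C$. Thus we may replace $H$ by $\tilde H$.

There are at most $g^{-C}$ variables, each of Gaussian variance at most $\rho^{-2}$. Removing the restriction $|a^\alpha|\le\ell^3$ therefore costs at most $e^{-c\ell^6}$.

It remains to compare the covariances. For a relevant bond $b'$, cut off $P^{-1}(\cdot,b')$ at distance $2\ell^2$ from $b'$ and regard it as a function $f$ on $\Lambda$. Exponential decay gives $\|P_\Lambda f-\delta_{b'}\|\le e^{-c\ell^2}$. Since $P_\Lambda\ge\rho^2$, we get $\|f-P_\Lambda^{-1}\delta_{b'}\|\le Ce^{-c\ell^2}$. Wick's formula completes the proof. $\square$

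### 4.2 Convexity of the effective action

**Lemma 4.3.** *The Hessian of $\Gamma$ in the free variables satisfies $|\Gamma''(x,y)|\le\ell^Ce^{-c_0|x-y|}$. For bulk sites $x$,*

$$\sum_y\Gamma''(x,y)=V''(\rho)+O(\eta\ell^C).$$

**Proof.** Denote derivatives in $r(x)$ by subscripts. Then

$$\Gamma''(x,y)=\mathbb E_rH_{xy}-\operatorname{Cov}_r(H_x,H_y).$$

The first claim follows from (4.1). By (2.6), up to errors $O(\eta\ell^C)$,

$$H_x=\tilde v'(\rho)+\frac\rho2\sum_{b\ni x}|a(b)|^2,\qquad\sum_yH_{xy}=\tilde v''(\rho)+\frac12\sum_{b\ni x}|a(b)|^2.$$

We use Lemma 4.2 for $|x-y|\le\ell^2$ and exponential decay for the other $y$. Under $\mathbb E_P$, the covariance of $|a(b)|^2$ and $|a(b')|^2$ is $2qP^{-1}(b,b')^2$, and each $b'$ has two endpoints. So the row sum equals

$$v''(\rho)+\frac q{\rho^2}+\frac q2\sum_{b\ni x}P^{-1}(b,b)-q\rho^2\sum_{b\ni x}P^{-2}(b,b)+O(\eta\ell^C).$$

The symbol of $P$ has the eigenvalue $\rho^2$ once and $\omega+\rho^2$ with multiplicity $d-1$. Hence

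$$\sum_{b\ni x}P^{-j}(b,b)=2\rho^{-2j}+2(d-1)\int_k(\omega+\rho^2)^{-j}.$$

The three multiples of $q/\rho^2$ cancel. What remains is

$$v''(\rho)+q(d-1)\int_k\Big(\frac1{\omega+\rho^2}-\frac{2\rho^2}{(\omega+\rho^2)^2}\Big)=V''(\rho).\qquad\square$$

**Proposition 4.4.** *Let $w(x)=e^{mx_1}$, with $0\le m\le M_S$ on a slab and $m=0$ on a torus. For $\xi$ supported on the free sites, uniformly in $r$ and in the frozen variables,*

$$\langle w\xi,g^2S''w^{-1}\xi\rangle=\|\partial\xi\|^2+(M_S^2-m^2)\|\xi\|^2+o(1)\big(\|\partial\xi\|^2+g^2\|\xi\|^2\big).$$

**Proof.** A temporal bond contributes

$$\cosh m\,|\partial\xi(b)|^2-(\cosh m-1)\big(\xi(b_-)^2+\xi(b_+)^2\big)$$

to $\langle\partial(w\xi),\partial(w^{-1}\xi)\rangle$. Spatial bonds are unaffected by $w$. As $m=O(g)$, this accounts for $\|\partial\xi\|^2-m^2\|\xi\|^2$.

By Lemma 4.3, conjugation by $w$ changes $\Gamma''$ by at most $g\ell^C$ in norm. Next, with sums over free sites,

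$$\langle\xi,\Gamma''\xi\rangle=\sum_x\Big(\sum_y\Gamma''(x,y)\Big)\xi(x)^2-\frac12\sum_{x,y}\Gamma''(x,y)\big(\xi(x)-\xi(y)\big)^2.$$

The last sum is $O(\ell^C)\|\partial\xi\|^2$, by exponential decay. Since $\xi$ vanishes on the ends, the sum of $\xi(x)^2$ over non-bulk sites is at most $C\ell^4\|\partial\xi\|^2$. Therefore

$$\big|\langle\xi,\Gamma''\xi\rangle-V''(\rho)\|\xi\|^2\big|\le\ell^C\big(\eta\|\xi\|^2+\|\partial\xi\|^2\big).$$

We multiply by $g^2$ and use $\eta\ell^C\to0$ and $g^2\ell^C\to0$. $\square$

### 4.3 Doubling a torus

Let $\mathcal K(\sigma,\sigma')$ be the small field integral over a slab with frozen data $\sigma,\sigma'$, where the terms inside the end slices have half weight. Let $\sigma_s,\sigma'_s$ be linear interpolations. Then

$$\log\frac{\mathcal K(\sigma_0,\sigma'_0)\,\mathcal K(\sigma_1,\sigma'_1)}{\mathcal K(\sigma_0,\sigma'_1)\,\mathcal K(\sigma_1,\sigma'_0)}=\int_0^1\!\!\int_0^1\operatorname{Cov}(F,F')\,ds\,ds'.\tag{4.2}$$

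Here the covariance is taken with data $(\sigma_s,\sigma'_{s'})$, and $F,F'$ are the derivatives of the action in $s,s'$. Each depends only on variables within distance $1$ of the corresponding end. If $|\Omega_\perp|\le g^{-C}$, their gradients are bounded by $g^{-C}$. The same identity holds when $r$ is fixed and only $a$ is integrated.

**Proposition 4.5.** *Fix $0<\varepsilon<1/8$ and let $C_0$ be the constant of Lemma A.1. For all powers of two $n\ge n_0$,*

$$C_0\delta_n\le e^{-(1-2\varepsilon)M_Sn}.\tag{4.3}$$

**Proof.** By Lemma A.1 it suffices to take $n=n_0$. By symmetry of the axes we consider $D_1(\mathbf n)$ with $\mathbf n\in\{n_0,2n_0\}^d$. Put $t=n_1$ and $m=(1-\varepsilon)M_S$. In (4.2) we condition on $r$:

$$\operatorname{Cov}(F,F')=\mathbb E\operatorname{Cov}_r(F,F')+\operatorname{Cov}(\mathbb E_rF,\mathbb E_rF').$$

By (4.1), the first term is bounded by $g^{-C}e^{-c_0t}$. The same estimate gives

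$$|(\mathbb E_rF)_x|=|\mathbb E_rF_x-\operatorname{Cov}_r(F,H_x)|\le g^{-C}e^{-c_0x_1},$$

and likewise $|(\mathbb E_rF')_x|\le g^{-C}e^{-c_0(t-x_1)}$.

By Proposition 4.4, $S$ satisfies (B.1) with $w=e^{mx_1}$ and $\gamma=\varepsilon V''(\rho)$. Lemma B.1(b) then bounds the second term by $g^{-C}e^{-mt}$. So (4.2) is bounded by $g^{-C}e^{-mt}$.

Let $Z_\eta$ be the partition function restricted to $\mathrm{Conf}_\eta$. We have

$$Z_\eta(\mathbf n)^2=\iint\mathcal K(\sigma,\sigma)\mathcal K(\sigma',\sigma'),\qquad Z_\eta(2_1\mathbf n)=\iint\mathcal K(\sigma,\sigma')\mathcal K(\sigma',\sigma).$$

The logarithm of the ratio of the integrands has the form (4.2). By Proposition 3.3, $0\le\log(Z/Z_\eta)\le g^{-C}e^{-c\ell^4}$ on both tori. Consequently,

$$D_1(\mathbf n)\le g^{-C}\big(e^{-mn_0}+e^{-c\ell^4}\big).$$

Since $M_Sn_0$ is of order $\ell^2$ and $g^{-C}=e^{C\ell}$, this gives (4.3). $\square$

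By Proposition A.2 the limit state $\langle\cdot\rangle$ exists. Let $\mathbb E$ now denote expectation on the cubic torus of side $2n_0$, conditioned on $\mathrm{Conf}_\eta$. Propositions A.2 and 3.3 show that

$$|\langle F\rangle-\mathbb EF|\le e^{-c\ell^2}\|F\|_\infty\tag{4.4}$$

for every observable supported in a cube of side $n_0$.

### 4.4 The scalar mass

**Proposition 4.6.** $m_S=(1+o(1))M_S$.

**Proof.** On the cubic torus of side $n\ge n_0$, (A.1) gives $\theta_j^n\le2\delta_n$ for $j\ge1$. By (4.3) and Proposition A.2(b), $m_S\ge(1-2\varepsilon)M_S$.

For the upper bound, let $f$ be a product of tent functions supported in a spatial cube of side $n_0$. We normalize it so that $\|f\|=1$, and then $\|\partial f\|^2\le Cn_0^{-2}=o(g^2)$. Put

$$F=g^{-1}\sum_{\mathbf x}f(\mathbf x)\min\{r(0,\mathbf x),2\rho\}.$$

Proposition A.2(c) gives

$$2(1-e^{-m_S})\operatorname{Var}F\le\operatorname{Var}(F-\tau_1F).\tag{4.5}$$

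By (4.4), both variances may be computed with $\mathbb E$, up to errors $o(1)$. In that measure $F$ is linear in $r$.

The Brascamp–Lieb inequality [BL76] states that $\operatorname{Var}O\le\mathbb E\langle\nabla O,(S'')^{-1}\nabla O\rangle$ for a density $e^{-S}$ with $S''>0$ on a convex set. We also have

$$\Big|\sum_{\mathbf x}f(\mathbf x)\big(\xi(0,\mathbf x)-\xi(1,\mathbf x)\big)\Big|\le\|\partial\xi\|.$$

Proposition 4.4 therefore yields $\operatorname{Var}(F-\tau_1F)\le1+o(1)$.

Next let $\xi(t,\mathbf x)=e^{-M_S|t|}f(\mathbf x)$, with $|t|$ the distance on the circle. Let $\mathcal D$ be the derivative in $r$ in the direction $g\xi$. Then $\mathcal DF=1$. Summing the geometric series in Proposition 4.4 gives $\mathcal D^2S=(2+o(1))M_S$.

Choose a smooth $0\le\zeta(r)\le1$ with $\|\nabla\zeta\|\le g^{-C}$, equal to $1$ for $\|r-\rho\|_\infty\le3\eta/4$ and to $0$ for $\|r-\rho\|_\infty=\eta$. The event $\zeta\ne1$ has probability at most $e^{-c\ell^4}$, while $F$ and $\mathcal DS$ are bounded by $g^{-C}$. Integration by parts gives

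$$\mathbb E[\zeta\,(F-\mathbb EF)\,\mathcal DS]=1+o(1),\qquad\mathbb E[\zeta\,(\mathcal DS)^2]=(2+o(1))M_S.$$

By the Cauchy–Schwarz inequality, $\operatorname{Var}F\ge(1-o(1))/(2M_S)$. Now (4.5) implies $m_S\le(1+o(1))M_S$. $\square$

### 4.5 The vector mass

In this subsection $T$ acts in the time direction. We write $(t;N)$ for the torus of time length $t$ with all spatial sides equal to $N$. We begin with one finite width.

**Lemma 4.7.** *Fix $0<m<M_V$. At width $N=n_0^3$, every eigenvalue with an odd eigenfunction satisfies $|\theta_j|\le e^{-m}$.*

**Proof.** Let $h\in[\ell^2,2\ell^2)$ be a power of two. Cut a long torus $(Rh;N)$ into $R$ slabs of thickness $h$. Call a slab good if all its layers are good.

Let $\sigma_i$ be the restriction of $W$ to the slice at time $ih$. We condition on $r$, on the set of good slabs, and on the unordered pairs $\{\sigma_i,\mathsf C\sigma_i\}$. Each $\sigma_i$ is then determined by a sign $s_i$. The weight of a slab is unchanged when both of its ends are conjugated. So the conditional law of the signs is proportional to

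$$\prod_{i=1}^R(1+J_is_{i-1}s_i),\qquad|J_i|\le1.$$

Choose $m<m'<M_V$. In a good slab we apply (4.2) at fixed $r$, interpolating between the two choices at each end. The left side has modulus $2|\log\frac{1+J_i}{1-J_i}|$. Lemma B.1(b), with the second weight of Lemma 4.1, gives $|J_i|\le g^{-C}e^{-m'h}$.

Put $\Theta=\prod_{i\le k}J_i$ and $\Theta'=\prod_{i>k}J_i$. The conditional mean of $s_0s_k$ is $(\Theta+\Theta')/(1+\Theta\Theta')$, whose modulus is at most $|\Theta|+|\Theta'|$. We average with Proposition 3.3. For an odd observable $F$ in the slice at time zero, this gives

$$|\langle F\,\tau_{kh}F\rangle_{(Rh;N)}|\le\|F\|_\infty^2(\vartheta^k+\vartheta^{R-k}),\qquad\vartheta=g^{-C}(e^{-m'h}+e^{-c\ell^4})\le e^{-mh}.$$

As $R\to\infty$, the left side tends to $\sum_j\theta_j^{kh}\langle\psi_j,F\psi_0\rangle^2$. If $\psi_j$ is odd and $\theta_j\ne0$, then $F=\operatorname{sign}\psi_j$ is an odd observable with $\langle\psi_j,F\psi_0\rangle>0$. Letting $k\to\infty$ proves the claim. $\square$

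**Proposition 4.8.** $m_V=M_V+o(1)$.

**Proof.** *Lower bound.* Let $Y\le X_1$ be the part of the sum $X_1$ coming from odd eigenfunctions. Define

$$Z^{\mathsf C}=\operatorname{Tr}(\mathsf CT^{n_1}),\qquad\mathcal T=\log(Z/Z^{\mathsf C})\ge0.$$

Then $e^{-\mathcal T}=1-2Y/(1+X_1)$, and hence

$$Y\le\mathcal T\le4Y\qquad\text{if }X_1\le1/4.\tag{4.6}$$

The number $Z^{\mathsf C}$ is the partition function with a twisted boundary condition in time. In each spatial direction it has a symmetric transfer operator, constructed as in Subsection 2.2. Its defects $D_i^{\mathsf C}$, $i\ge2$, are defined as in (2.3) and satisfy

$$\mathcal T(2_i\mathbf n)-2\mathcal T(\mathbf n)=D_i^{\mathsf C}(\mathbf n)-D_i(\mathbf n).\tag{4.7}$$

Let $N\ge t\ge n_0$ be powers of two. We claim that for $n_1=t$ and spatial sides in $\{N,2N\}$,

$$D_1(\mathbf n)\le2(2N/t)^{d-1}\delta_t,\qquad D_i^{\mathsf C}(\mathbf n)\le e^{-M_SN/2}.\tag{4.8}$$

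For the first bound, we reach $\mathbf n$ from $(t;t)$ by doubling spatial sides one at a time, keeping their ratios at most $2$. Lemma A.1, applied to $Z$ as a function of the spatial sides at time length $2t$, shows that $D_i(2_1\mathbf n')\le\delta_t$ for every intermediate $\mathbf n'$. By (A.3), $D_1+\delta_t$ at most doubles at each step.

For the second bound, first let the spatial sides lie in $\{t,2t\}$. Then (4.6), (4.7), (A.1) and Lemma A.1(a) give

$$D_i^{\mathsf C}(\mathbf n)\le\delta_t+4X_1(2_i\mathbf n)\le217\,\delta_t.$$

Lemma A.1(b), applied to $Z^{\mathsf C}$ at fixed time length $t$, bounds the defect at scale $N$ by $(217C_0\delta_t)^{N/t}$. Together with (4.3) this proves (4.8).

Now take $N=n_0t$. By (4.3) and (4.8), we have $X_1\le1/4$ and $D_i^{\mathsf C}\le e^{-M_Vt}$. We double all spatial sides using (4.7), and apply (4.6). This gives

$$Y(t;2N)\le32u_t,\qquad u_t:=Y(t;n_0t)+e^{-M_Vt}.$$

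Since $Y(2t;2N)\le Y(t;2N)^2$, we obtain

$$u_{2t}\le1025\,u_t^2.\tag{4.9}$$

We start this recursion at $t_0=n_0^2$. Fix $0<m_1<m<M_V$. By (4.3) and (4.8), $X_1(n_0;n_0^3)\le1$. Lemma 4.7 then gives $Y(t_0;n_0^3)\le e^{-m(t_0-n_0)}$, so that $1025\,u_{t_0}\le e^{-m_1t_0}$.

By (4.9), $u_t\le e^{-m_1t}$ for all powers of two $t\ge t_0$. Thus the eigenvalues with odd eigenfunctions satisfy $|\theta_j|\le e^{-m_1}$ at all large widths. Proposition A.2(b) gives $m_V\ge m_1$.

*Upper bound.* Let $p$ be a plaquette in the $(2,3)$-plane at time zero. Let $F=\operatorname{curl}a^1(p)$, where $a^1$ is the coefficient of the imaginary unit $i$. This is an odd observable, bounded by $4/g$. For fixed $t$, (4.4) and Lemma 4.2 give $\langle F\,\tau_tF\rangle\to\mathbb E_P[F\,\tau_tF]$ as $g\to0$.

On the range of $\operatorname{curl}^*$, the operator $P$ equals $-\Delta+\rho^2$. Hence

$$\mathbb E_P[F\,\tau_tF]=\int_{[-\pi,\pi]^{d-1}}\frac{d\mathbf k}{(2\pi)^{d-1}}\,(4-2\cos k_2-2\cos k_3)\,\frac{e^{-t\epsilon(\mathbf k)}}{2\sinh\epsilon(\mathbf k)},$$

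where $4\sinh^2(\epsilon(\mathbf k)/2)=\rho^2+\omega(0,\mathbf k)$. The exponential decay rate of this integral is $\epsilon(0)=M_V$. In Proposition A.2(c) we let first $g\to0$ and then $t\to\infty$. This gives $\limsup_{g\to0}m_V\le M_V$. $\square$

### 4.6 The main results

**Proof of Theorem 1.** Combine Lemma 2.1 with Propositions 4.5, A.2, 4.6 and 4.8. $\square$

**Proof of Theorem 2.** For $\mu=\mu_0$,

$$V'(r)=r^3\Big(\kappa-q(d-1)\int_k\frac1{\omega(\omega+r^2)}\Big).$$

The integral diverges as $r\to0$, because $d\le4$. So $\min V<0$. For $d=4$ we obtain

$$\kappa=3q\int_k\frac1{\omega(\omega+\rho^2)},\qquad V''(\rho)=6q\rho^4\int_k\frac1{\omega(\omega+\rho^2)^2}.$$

In particular $\rho\to0$ as $\kappa\to\infty$. Since $\omega(k)=|k|^2+O(|k|^4)$, the first integral is $\frac1{8\pi^2}\log\frac1\rho+O(1)$, and the second is asymptotic to $(16\pi^2\rho^2)^{-1}$. As $M_V/\rho\to1$, both formulas follow from Theorem 1. $\square$

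## A The doubling criterion

The argument of this appendix is due to [Op26, Section 2], where it is given in two dimensions; see also [Gr26]. We include a proof of the version used above.

Let $Z>0$ be a function of at most four side lengths, all powers of two. Assume that in each variable it is the trace of the corresponding power of a self-adjoint Hilbert–Schmidt operator. Define $X_i$, $D_i$ and $\delta_n$ as in (2.3). From $e^{-D_i(\mathbf n)}=(1+X_i(2_i\mathbf n))/(1+X_i(\mathbf n))^2$ we get

$$\log(1+X_i)\le D_i\le2X_i.\tag{A.1}$$

Since $X_i(2_i\mathbf n)\le X_i(\mathbf n)^2$, it follows that

$$D_i(2_i\mathbf n)\le8D_i(\mathbf n)^2\qquad\text{if }D_i(\mathbf n)\le1.\tag{A.2}$$

The expression $D_i(2_j\mathbf n)-2D_i(\mathbf n)$ is symmetric in $i\ne j$. Therefore

$$D_i(2_j\mathbf n)\le2D_i(\mathbf n)+D_j(2_i\mathbf n).\tag{A.3}$$

**Lemma A.1.** *Let $C_0=8\cdot27^2$ and suppose that $C_0\delta_n\le1$.*

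*(a) If $n_i\in\{n,2n\}$ and the other sides lie in $\{n,2n,4n\}$, then $D_i(\mathbf n)\le27\delta_n$.*

*(b) For powers of two $N\ge n$, we have $C_0\delta_N\le(C_0\delta_n)^{N/n}$.*

**Proof.** For (a), we show by induction that $D_i(\mathbf n)\le3^k\delta_n$ when $k\le3$ sides equal $4n$. The case $k=0$ is the definition of $\delta_n$. If $k\ge1$ and $n_i=n$, write $\mathbf n=2_j\mathbf n'$ with $n_j'=2n$. Both terms on the right of (A.3) are then covered by the induction hypothesis. The case $n_i=2n$ follows from the case $n_i=n$ by (A.2).

Now (a) and (A.2) give $\delta_{2n}\le C_0\delta_n^2$. Iterating this proves (b). $\square$

We return to the Higgs model.

**Proposition A.2.** *Suppose that $C_0\delta_n\le1/2$.*

*(a) The limit state along cubic tori exists. For $F$ supported in a cube of side $n$,*

$$|\langle F\rangle-\langle F\rangle_{(2n,\dots,2n)}|\le C\delta_n\|F\|_\infty.$$

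*(b) If $|\theta_j|\le e^{-m}$ for $j\ge1$ at all large widths, then $m_S\ge m$. If this bound holds for the odd eigenfunctions, then $m_V\ge m$.*

*(c) For an observable $F$ in one time slice, $|\operatorname{Cov}(F,\tau_tF)|\le e^{-m_St}\operatorname{Var}F$. If $F$ is odd, the same holds with $m_V$.*

**Proof.** Fix a direction $i$. Let $\hat F$ be the kernel of $\hat T^n$ across a slab containing the cube, with $F$ inserted. Pointwise $|\hat F|\le\|F\|_\infty\hat T^n$, so the operator norm of $\hat F$ is at most $\|F\|_\infty$. For $\mathbf n\in\{2n,4n\}^d$, Lemma A.1(a) and (A.1) give

$$\langle F\rangle_{\mathbf n}=\frac{\operatorname{Tr}(\hat F\hat T^{n_i-n})}{\operatorname{Tr}\hat T^{n_i}}=\langle\psi_0,\hat F\psi_0\rangle+O(\delta_n)\|F\|_\infty.$$

The main term does not depend on $n_i$. We change the sides from $2n$ to $4n$ one at a time, and repeat at all larger scales. The errors are summable by Lemma A.1(b). This proves (a). It also shows that the ground state expectations converge to the same limit as the width grows.

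In the ground state, a covariance across a time gap $t$ has the form

$$\langle\psi_0,\hat F\,(\hat T^t-|\psi_0\rangle\langle\psi_0|)\,\hat F'\psi_0\rangle.$$

If $F'$ is odd, so is $\hat F'\psi_0$. The resulting bounds are uniform in the width and pass to the limit, which gives (b).

For $F$ in one slice, this covariance is the $t$-th moment of a positive measure on $[-1,1]$. That property survives the limit, where the total mass is $\operatorname{Var}F$. The decay of the even moments forces the support to lie in $[-e^{-m_S},e^{-m_S}]$, or in $[-e^{-m_V},e^{-m_V}]$ if $F$ is odd. This gives (c). $\square$

## B A contraction lemma for measures

Part (b) below is a covariance bound of Helffer–Sjöstrand type [HS94]. We derive it from the standard coupling of Langevin dynamics, cf. [FS97].

**Lemma B.1.** *Let $I$ be a finite product of compact intervals and $H\in C^2(I)$. Let $\nu_H$ be the probability measure on $I$ proportional to $e^{-H}$. Suppose that a positive diagonal matrix $w$ and a number $\gamma>0$ satisfy*

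$$\langle w\xi,H''w^{-1}\xi\rangle\ge\gamma\|\xi\|^2\tag{B.1}$$

*everywhere on $I$, for all $\xi$.*

*(a) For any $\tilde H\in C^2(I)$ there is a coupling $(X,\tilde X)$ of $\nu_H$ and $\nu_{\tilde H}$ such that, almost surely,*

$$\|w(X-\tilde X)\|\le\gamma^{-1}\sup\|w\nabla(H-\tilde H)\|.$$

*(b) For smooth $F,F'$,*

$$|\operatorname{Cov}_{\nu_H}(F,F')|\le\gamma^{-1}\sup\|w\nabla F\|\,\sup\|w^{-1}\nabla F'\|.$$

**Proof.** Consider the diffusions with drifts $-\nabla H$ and $-\nabla\tilde H$, the same noise $\sqrt2\,dB_t$, and normal reflection at the boundary of $I$. Start them in their invariant measures $\nu_H$ and $\nu_{\tilde H}$.

The difference $u=X-\tilde X$ is continuous and of locally bounded variation. Since $I$ is a product of intervals, the reflection terms can only decrease each $|u_i|$. Integrating $H''$ along the segment from $\tilde X$ to $X$ and using (B.1) with $\xi=wu$, we get

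$$\tfrac12\,d\|wu\|^2\le\Big(-\gamma\|wu\|^2+\|wu\|\sup\|w\nabla(H-\tilde H)\|\Big)dt.$$

Any weak limit of the joint laws as $t\to\infty$ is a coupling with property (a).

For (b), apply (a) to $\tilde H=H-sF$. The expectations of $F'$ under the two measures differ by at most $|s|\gamma^{-1}\sup\|w\nabla F\|\sup\|w^{-1}\nabla F'\|$. Divide by $|s|$ and let $s\to0$. $\square$

## References

[Ba85] T. Bałaban, The variational problem and background fields in renormalization group method for lattice gauge theories, *Commun. Math. Phys.* 102 (1985), 277.

[BBIJ84] T. Bałaban, D. Brydges, J. Imbrie, A. Jaffe, The mass gap for Higgs models on a unit lattice, *Ann. Phys.* 158 (1984), 281.

[BJ85] T. Bałaban, A. Jaffe, Constructive gauge theory, Erice lectures, 1985.

[BCK04] M. Biskup, L. Chayes, S. Kivelson, Order by disorder, without order, in a two-dimensional spin system with $O(2)$ symmetry, *Ann. Henri Poincaré* 5 (2004), 1181.

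[BL76] H. J. Brascamp, E. H. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, *J. Funct. Anal.* 22 (1976), 366.

[Ch24] S. Chatterjee, A scaling limit of $SU(2)$ lattice Yang–Mills–Higgs theory, arXiv:2401.10507.

[CW73] S. Coleman, E. Weinberg, Radiative corrections as the origin of spontaneous symmetry breaking, *Phys. Rev. D* 7 (1973), 1888.

[DST24] W. Dybalski, A. Stottmeister, Y. Tanimoto, The Bałaban variational problem in the non-linear sigma model, arXiv preprint, March 2024.

[FILS78] J. Fröhlich, R. Israel, E. H. Lieb, B. Simon, Phase transitions and reflection positivity I, *Commun. Math. Phys.* 62 (1978), 1.

[FS97] T. Funaki, H. Spohn, Motion by mean curvature from the Ginzburg–Landau $\nabla\phi$ interface model, *Commun. Math. Phys.* 185 (1997), 1.

[Gr26] T. Grover, Extensions of the Haldane gap proof: higher dimensions, near degeneracy, fermions and tensor-network states, arXiv:2611.07400.

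[HS94] B. Helffer, J. Sjöstrand, On the correlation for Kac-like models in the convex case, *J. Stat. Phys.* 74 (1994), 349.

[KMR95] C. Kopper, J. Magnen, V. Rivasseau, Mass generation in the large $N$ Gross–Neveu model, *Commun. Math. Phys.* 169 (1995), 121.

[Mi26] T. Misumi, Glueball bound state and mass gap at weak coupling in $SU(2)$ lattice gauge theory on $\mathbb R^2\times T^2$ with 't Hooft flux, arXiv:2612.00849.

[Op26] OpenAI, Sharp mass bounds for the two-dimensional $O(4)$ model, preprint, September 2026, github.com/openai/math.

[OS78] K. Osterwalder, E. Seiler, Gauge field theories on a lattice, *Ann. Phys.* 110 (1978), 440.

[RYZ26] F. Rajasekaran, O. Yakir, Y. Zhou, Gaussian limits of lattice Higgs models with complete symmetry breaking, arXiv:2603.24555.

[Se82] E. Seiler, *Gauge Theories as a Problem of Constructive Quantum Field Theory and Statistical Mechanics*, Lecture Notes in Physics 159, Springer, 1982.
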